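\documentclass[12pt,oneside]{article}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rems}{Remark}

\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ipd}[2]{\langle{#1},{#2}\rangle}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\DL}{\Gamma^{\dagger}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
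\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hV}{\widehat{V}}

\begin{document}

\title{Absolute continuity for Schr\"{o}dinger equations periodic in space and time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\ri\partial_t\psi=(-\Delta+V)\psi$ on $\R^d$ for smooth
real $V$ which is periodic in both $t$ and $x$. When $d=1$, and when $d=2$ and
the lattice is rational or Diophantine, we prove that the propagator over one
period has purely absolutely continuous spectrum and that every solution spreads
ballistically. No restriction is placed on the size of $V$ or on the frequency.
The proof passes through a result valid in all dimensions: for almost every
quasi-momentum the corresponding propagator on the torus has pure point spectrum.
\end{abstract}

\section{Introduction}

A particle in a periodically driven crystal is described by the equation
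\begin{equation}
\label{eq:basic}
\ri\partial_t\psi=\bigl(-\Delta+V(t,x)\bigr)\psi,\qquad x\in\R^d,
\end{equation}
where $V$ is real-valued, has period $T$ in $t$, and is periodic in $x$ with
respect to a lattice $\Gamma\subset\R^d$. Let $U(t)$ be the unitary operator on
$L^2(\R^d)$ which sends $\psi(0)$ to $\psi(t)$. The long time behaviour of
solutions is governed by the spectral type of $U(T)$. If $V$ does not depend on
$t$ the spectrum is purely absolutely continuous, by the theorem of Thomas
(\cite{T}), and the motion is ballistic (\cite{AK}). Do these properties survive
the driving?

For lattice models they need not. Dunlap and Kenkre (\cite{DK}) found that an
oscillating field of suitable amplitude makes the band of a tight-binding chain
exactly flat, so that the particle remains localised; see also \cite{Hol}. In
the continuum the difficulty is that the quasi-energy operator
$-\ri\partial_t-\Delta+V$ is not elliptic. Infinitely many bands are folded onto
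one circle, the Bloch fibres do not have compact resolvent, and the analytic band
functions on which Thomas' argument depends are not available
(see \cite[\S4]{K}). Effective models describe some solutions for long finite
times (\cite{SW}). Apart from potentials which become static in a moving frame,
we know of no result which determines the spectral type of $U(T)$, even for $d=1$
and small $V$.

Let $\DL$ be the dual lattice. We call $\Gamma$ \emph{rational} if the inner
products of vectors in $\DL$ all lie in $\sigma\Z$ for some $\sigma>0$. We call
$\Gamma\subset\R^2$ \emph{Diophantine} if there are $m_0\in\DL$ and $c>0$ with
$\abs{m_0\cdot k}\ge c\abs{k}^{-2}$ for all non-zero $k\in\DL$. The square and
hexagonal lattices are rational, while almost every planar lattice is Diophantine.

\begin{theorem}
\label{thm:main}
Let $V\in C^\infty(\R\times\R^d)$ be real-valued and periodic with respect to
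$T\Z\times\Gamma$. Assume one of the following:
\begin{itemize}
\item[\upshape (i)] $d=1$.
\item[\upshape (ii)] $d=2$ and $\Gamma$ is rational.
\item[\upshape (iii)] $d=2$ and $\Gamma$ is Diophantine.
\end{itemize}
Then the spectrum of $U(T)$ is purely absolutely continuous. Furthermore, for
every $\psi\in L^2(\R^d)$,
\begin{equation}
\label{eq:ballistic}
\lim_{\epsilon\to0}\,\limsup_{t\to+\infty}
\int_{\abs{x}\le\epsilon t}\abs{U(t)\psi(x)}^2\,\rd x=0.
\end{equation}
\end{theorem}

\begin{rems}
Consider the potential $V_0(x)+F(t)\cdot x$, where $V_0$ and $F$ are smooth and
periodic and $F$ has mean zero. A gauge transformation and a translation, both
periodic in $t$, reduce it to $V_0(x+X(t))$ with $X$ periodic. Thus, under
(i), (ii) or (iii), the exact localisation found in \cite{DK} never occurs in the
continuum.
\end{rems}

\begin{rems}
We do not settle the question for $d\ge3$, for the null set of planar lattices
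which are neither rational nor Diophantine, or for $V$ which is merely bounded.
\end{rems}

One ingredient of theorem \ref{thm:main} holds in greater generality.
For $\theta\in\R^d$ let $U_\theta(t)$ be the propagator of
$(-\ri\nabla+\theta)^2+V(t,x)$ on the torus $\R^d/\Gamma$.

\begin{theorem}
\label{thm:fibre}
Let $d\ge1$, let $\Gamma$ be any lattice and let $V$ be smooth, real-valued and
periodic with respect to $T\Z\times\Gamma$. For almost every $\theta$ the
operator $U_\theta(T)$ has pure point spectrum, its eigenvalues have finite
multiplicity, and its eigenfunctions are smooth.
\end{theorem}

For such $\theta$ every orbit is precompact in $L^2$, and a dense set of orbits
is bounded in all Sobolev norms. Earlier work on the torus concerns a fixed
$\theta$, usually $0$. Howland (\cite{H2}) excluded absolutely continuous
spectrum when the gaps of the unperturbed operator grow, and Bourgain
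(\cite{B1,B2}) proved that Sobolev norms grow more slowly than any power of $t$.
Pure point spectrum or boundedness has been obtained for small potentials, either
for most frequencies (\cite{EK}) or in a resonant case on the circle (\cite{W}).
In theorem \ref{thm:fibre} the potential and frequency are arbitrary, and the
quasi-momentum is the only parameter.

\medskip

Our scheme has a parallel in Elton's work \cite{E} on superexponential decay for
$\Delta u=Vu$. There a Bloch-Floquet decomposition is followed by a Carleman
estimate with a linear weight, whose constant is supplied by a gap in the
spectrum of an operator on a torus. Rationality of the lattice provides gaps of a
uniform size, and such gaps suffice if the perturbation is small at infinity.
We use the weight $\re^{\lambda\be\cdot x}$ and the gap at $0$ in the spectrum of
$\be\cdot(-\ri\nabla+\theta)$, with `infinity' taken in momentum space. For large
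$\lambda$ the resulting estimate is that of \cite{T}. The main point is that it
persists for all $\lambda>0$, up to a compact error. This lets us continue an
eigenvalue, known only on a measurable set of real $\theta$, to a complex domain
which touches that set. A boundary uniqueness theorem then replaces the
analyticity of band functions.

Three ideas are borrowed. Lemma \ref{lem:chain} is a form of the
clustering lemma of Granville and Spencer, as used by Bourgain (\cite{B1}). The
removal of double resonances by varying a parameter is standard in localisation
theory (see \cite{BG}, for example). The choice of a long lattice direction, in
order to discard low Fourier modes of the potential, is modelled on Sobolev's
treatment of magnetic operators (\cite{So}).

In \S\ref{sec:whole} theorem \ref{thm:main} is deduced from theorem
\ref{thm:fibre} and two propositions. The first of these is proved, along with
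theorem \ref{thm:fibre}, in \S\ref{sec:fibre}. The second contains the Carleman
estimate and is proved in \S\ref{sec:carl}.

\section{Whole-space result}
\label{sec:whole}

Let $K=-\ri\partial_t-\Delta+V$, acting on $L^2((\R/T\Z)\times\R^d)$. Then
$\re^{-\ri TK}$ is unitarily equivalent to $I\otimes U(T)$ (see \cite{H1}). The
Gelfand transform, which sends $\psi$ to
$\sum_{l\in\Gamma}\re^{-\ri\theta\cdot(x+l)}\psi(x+l)$, represents $K$ as the
direct integral over a unit cell of $\DL$ of the operators
\[
K(\theta)=-\ri\partial_t+(-\ri\nabla+\theta)^2+V .
\]
The relation between $K(\theta)$ and $U_\theta(T)$ is the same. In particular
$K(\theta)u=Eu$ precisely when $u$ is $T$-periodic and
$U_\theta(t)u(0)=\re^{-\ri Et}u(t)$.

Set $\omega=2\pi/T$ and $\cZ=\Z\times\DL$, with points $\xi=(n,k)$. Using Fourier
series we work on $\ell^2(\cZ)$, where
\[
K(\theta)=p(\theta)+V,\qquad p(\theta)=\omega n+(k+\theta)\cdot(k+\theta),
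\]
and $V$ acts as convolution with a rapidly decreasing sequence $\hV$. This also
defines $K(\theta)$ for $\theta\in\C^d$, on the maximal domain of $p(\theta)$.
Subtracting its spatial mean from $V$ only multiplies $U(t)$ by a scalar, so we
assume $\hV(n,0)=0$ for all $n$.

Fix $\nu=4d+2$. For real $\theta$ and $E$, an \emph{$L$-quasimode} at $E$ is a
unit vector $\psi$, supported in $\{\abs{k}\le L\}$, with
$\norm{(K(\theta)-E)\psi}\le L^{-\nu}$.

\begin{proposition}
\label{prop:compact}
For almost every $\theta\in\R^d$ the following holds. If $E$ is an eigenvalue of
$K(\theta)$, $L_j\to\infty$ and $\psi_j$ is an $L_j$-quasimode at $E$, then a
subsequence of $\psi_j$ converges in norm to an eigenvector with eigenvalue $E$.
\end{proposition}

Given $\theta\in\R^d$ and a unit vector $\be$, let $v$ denote multiplication by
$\be\cdot(k+\theta)$. For $\zeta=s+\ri\lambda$ put
\[
K_\zeta=K(\theta+\zeta\be)=K(\theta)+2\zeta v+\zeta^2 .
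\]
Formally $K_{\ri\lambda}=\re^{\lambda\be\cdot x}K(\theta)\re^{-\lambda\be\cdot x}$.
For $\lambda>0$ the domain of $K_\zeta$ is $\Dom K(\theta)\cap\Dom v$. Hence
$K_\zeta$ is a holomorphic family of type (A) on the upper half-plane
(\cite[chapter VII]{Ka}).

\begin{proposition}
\label{prop:carl}
Assume {\upshape(i)}, {\upshape(ii)} or {\upshape(iii)} of theorem \ref{thm:main},
and let $Y\subset\R^d$ be a bounded set of positive measure. There are a unit
vector $\be$, constants $\delta,\lambda_0,C>0$ and a set $Y'\subseteq Y$ of positive
measure such that the following hold whenever $\theta\in Y'$, $\lambda>0$ and
$\abs{\Imag z}\le\delta\lambda$.
\begin{itemize}
\item[\upshape (a)]
If $\abs{s}\le\lambda\le\lambda_0$, any $\phi\in\Dom K_\zeta$ can be written as
$\phi_0+\phi_1$, where $\phi_0$ is supported in
$\{\abs{k}\le2\lambda^{-1/(\nu+2)}\}$ and
\begin{equation}
\label{eq:carl}
\norm{(K_\zeta-z)\phi_0}+\delta\lambda\norm{\phi_1}
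\le C\norm{(K_\zeta-z)\phi}+\lambda^2\norm{\phi}.
\end{equation}
\item[\upshape (b)]
If $\abs{s}\le\lambda\le\lambda_0$ or $s=0$, then $K_\zeta-z$ is Fredholm of
index $0$. It is invertible if $s=0$ and $\lambda$ is large.
\end{itemize}
\end{proposition}

We first organise the eigenvalues of the fibres. The eigenprojection of
$K(\theta)$ at $E$ is the strong limit of
$-\ri\epsilon(K(\theta)-E-\ri\epsilon)^{-1}$ as $\epsilon\to0$, so it is a Borel
function of $(\theta,E)$. Combine this with theorem \ref{thm:fibre}, the
Lusin-Novikov selection theorem and Lusin's theorem. After discarding a null set
of $\theta$, the pairs $(\theta,E)$ with $E$ an eigenvalue are covered by countably
many graphs of the following kind, which we call \emph{bands}. The function $E$ is
defined and continuous on a compact set $G$ in the interior of the unit cell, and
the eigenspace has an orthonormal basis $u_1(\theta),\dots,u_q(\theta)$ which is
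continuous on $G$ in the norm $\norm{(1+\abs{\xi})u}$. The group velocity of a band is
\[
\bg(\theta)=2\ipd{(k+\theta)u_1(\theta)}{u_1(\theta)}\in\R^d .
\]

\begin{lemma}
\label{lem:band}
On any band, uniformly for $\theta,\theta'\in G$,
\begin{equation}
\label{eq:whitney}
E(\theta')-E(\theta)=\bg(\theta)\cdot(\theta'-\theta)+o(\abs{\theta'-\theta}).
\end{equation}
If $\theta$ is a density point of $G$ then
$2\ipd{(k+\theta)u}{u'}=\bg(\theta)\ipd{u}{u'}$ for all $u,u'$ in the eigenspace.
\end{lemma}

\begin{proof}
The eigenvalue equations give
\[
\bigl(E(\theta')-E(\theta)\bigr)\ipd{u_i(\theta')}{u_j(\theta)}
=(\theta'-\theta)\cdot\ipd{(2k+\theta+\theta')u_i(\theta')}{u_j(\theta)}.
\]
Taking $i=j=1$ yields \eqref{eq:whitney}. For general $i,j$ we then find that the
product of $\theta'-\theta$ with
$2\ipd{(k+\theta)u_i(\theta)}{u_j(\theta)}-\bg(\theta)\delta_{ij}$ is
$o(\abs{\theta'-\theta})$. At a density point this vector must vanish.
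\end{proof}

An eigenvalue of $K(\theta)$ need not be isolated. If its velocity is zero,
however, it gives rise to isolated eigenvalues for nearby complex quasi-momenta.

\begin{lemma}
\label{lem:cone}
Suppose $\theta$ satisfies the conclusions of theorem \ref{thm:fibre} and
propositions \ref{prop:compact} and \ref{prop:carl}. Let $E$ be an eigenvalue of
$K(\theta)$ with eigenspace $\cN$, and suppose $v\cN\perp\cN$. For each
$\epsilon\in(0,\delta)$ there is $\lambda_1>0$ with the following property. If
$\abs{s}<\lambda<\lambda_1$, the spectrum of $K_\zeta$ in the disc
$\abs{z-E}\le\delta\lambda$ is a non-empty finite set of eigenvalues of finite
algebraic multiplicity, and these all satisfy $\abs{z-E}<\epsilon\lambda$.
\end{lemma}

\begin{proof}
Consider sequences with $\abs{s_j}\le\lambda_j\to0$,
$\abs{z_j-E}\le\delta\lambda_j$, $\norm{\phi_j}=1$ and
$\norm{(K_{\zeta_j}-z_j)\phi_j}=o(\lambda_j)$. Split $\phi_j$ as in
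\eqref{eq:carl} and set $L_j=2\lambda_j^{-1/(\nu+2)}$. Then
$\norm{\phi_{j,1}}\to0$, while
\[
\norm{(K(\theta)-E)\phi_{j,0}}=O(\lambda_jL_j)=O(L_j^{-\nu-1}).
\]
By proposition \ref{prop:compact} a subsequence of $\phi_j$ converges to a unit
vector $u\in\cN$. Along it
\[
o(\lambda_j)=\ipd{(K_{\zeta_j}-z_j)\phi_j}{u}
=(E-z_j)\ipd{\phi_j}{u}+2\zeta_j\ipd{\phi_j}{vu}+O(\lambda_j^2).
\]
Since $\ipd{u}{vu}=0$ we obtain $z_j-E=o(\lambda_j)$.

It follows that there is $c>0$ such that
$\norm{(K_\zeta-z)\phi}\ge c\lambda\norm{\phi}$ whenever $\abs{s}\le\lambda$,
$\lambda$ is small and $\epsilon\lambda\le\abs{z-E}\le\delta\lambda$. By
proposition \ref{prop:carl}(b) this annulus lies in the resolvent set. By the
analytic Fredholm theorem the spectrum inside it consists of finitely many
eigenvalues of finite multiplicity.

If there were none, the maximum principle would give
$\norm{(K_\zeta-E)^{-1}}\le(c\lambda)^{-1}$. Take a unit vector $u\in\cN$. As
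$vu\perp\cN$ there is a finitely supported $u'$ with
$\norm{(K(\theta)-E)u'+2vu}<c/4$. Then
\[
\norm{(K_\zeta-E)(u+\zeta u')}\le c\abs{\zeta}/4+O(\lambda^2),
\]
which is incompatible with this resolvent bound for small $\lambda$.
\end{proof}

We shall use the following classical fact (\cite[chapter 10]{D}). A bounded
holomorphic function on a Jordan domain with rectifiable boundary has
non-tangential limits almost everywhere, and if these vanish on a set of positive
length then the function is identically zero.

\begin{proposition}
\label{prop:velocity}
Under the assumptions of theorem \ref{thm:main}, the group velocity of every band
is non-zero almost everywhere on $G$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a set $Y$ of positive measure, consisting of density
points of $G$, on which $\bg=0$ and the conclusions of theorem \ref{thm:fibre} and
proposition \ref{prop:compact} hold. Take $\be$, $\delta$ and $Y'$ from
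proposition \ref{prop:carl}. By Fubini's theorem there is $\theta_0$ for which
$F=\{r\in\R:\theta_0+r\be\in Y'\}$ has positive measure. Write
$E(r)=E(\theta_0+r\be)$ and $K_\zeta=K(\theta_0+\zeta\be)$.

By lemma \ref{lem:band} we may apply lemma \ref{lem:cone} at each $r\in F$; do so
with $\epsilon=\delta/4$. Now replace $F$ by a subset of positive outer measure on
which $\lambda_1$ is constant, whose diameter is less than $\lambda_1/2$, and on which
\begin{equation}
\label{eq:flat}
\abs{E(r)-E(r')}\le\delta\abs{r-r'}/8.
\end{equation}
The last requirement can be met because of \eqref{eq:whitney}. Define Lipschitz
Jordan domains $\cW'\subset\cW$ by
\begin{align*}
\cW&=\{s+\ri\lambda:\dist(s,F)<\lambda<\lambda_1\},\\
\cW'&=\{s+\ri\lambda:2\dist(s,F)<\lambda<\lambda_1/2\}.
\end{align*}
For $\zeta\in\cW$ choose $r\in F$ with $\abs{s-r}<\lambda$, and let $\Sigma(\zeta)$
be the list of eigenvalues of $K_\zeta$ in $\abs{z-E(r)}\le\delta\lambda$,
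repeated according to multiplicity. They lie within $\delta\lambda/4$ of $E(r)$.
By \eqref{eq:flat} another choice of $r$ moves $E(r)$ by at most
$\delta\lambda/4$, so $\Sigma(\zeta)$ does not depend on the choice. Analytic
perturbation theory shows that the length of the list is constant and that its
symmetric polynomials are holomorphic on $\cW$.

Let $f(\zeta)$ be the mean of $\Sigma(\zeta)$. In the cone $\abs{s-r}<\lambda$ we
have $\abs{f(\zeta)-E(r)}\le\delta\lambda/4$. Lemma \ref{lem:cone} for arbitrary
$\epsilon$ improves this to $o(\lambda)$ as $\zeta\to r$. Cauchy's estimate on
discs of radius $\lambda/5$ then shows that $f'$ is bounded on $\cW'$ and that
$f'(r+\ri\lambda)\to0$ as $\lambda\to0$ for each $r\in F$. The set of
$r\in\overline{F}$ with this property is Borel, so it has positive length. Hence
$f'\equiv0$, and $E(r)$ is equal to a constant $E_0$ on $F$.

The same uniqueness theorem now applies to $\prod_{z\in\Sigma(\zeta)}(z-E_0)$. We
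conclude that $E_0$ is an eigenvalue of $K_\zeta$ for every $\zeta\in\cW'$. On the
other hand, fix $r\in F$. By proposition \ref{prop:carl}(b), $K_\zeta-E_0$ is
Fredholm on a connected neighbourhood of the ray $r+\ri(0,\infty)$, and it is
invertible far along this ray. It is therefore invertible off a discrete subset of
the neighbourhood. Since the ray meets $\cW'$ we have a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
By \eqref{eq:whitney} and Whitney's extension theorem, each band is the
restriction of a $C^1$ function whose gradient on $G$ is $\bg$. If $S\subset\R$ is
a Borel null set, proposition \ref{prop:velocity} then shows that
$\{\theta\in G:E(\theta)\in S\}$ is null. Thus for almost every $\theta$ the
operator $K(\theta)$ has no eigenvalue in $S$. Its spectrum is pure point, so
$1_S(K(\theta))=0$. Hence $1_S(K)=0$, and $K$ and $U(T)$ are purely absolutely
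continuous.

Let $\mathbf{G}$ be the vector of commuting self-adjoint operators on $L^2(\R^d)$
which acts on each eigenspace of $U_\theta(T)$ as multiplication by the
corresponding group velocity. We claim that, for $\eta\in\R^d$,
\begin{equation}
\label{eq:asympvel}
U(t)^*\re^{\ri\eta\cdot x/t}U(t)\to\re^{\ri\eta\cdot\mathbf{G}}
\quad\text{strongly as $t\to+\infty$.}
\end{equation}
It is enough to check this on functions $\psi$ with Gelfand transform
$a(\theta)u_i(\theta)|_{t=0}$, where $u_i$ belongs to a band and $a$ is bounded and
vanishes off $G$, since these span a dense subspace. The transform of $U(t)\psi$
is $a(\theta)\re^{-\ri tE(\theta)}u_i(\theta)|_{t}$, and multiplication by
$\re^{\ri\eta\cdot x/t}$ replaces $\theta$ with $\theta-\eta/t$. The set where
exactly one of these two points lies in $G$ has measure tending to $0$. Where both
do, \eqref{eq:whitney} gives
$tE(\theta-\eta/t)=tE(\theta)-\eta\cdot\bg(\theta)+o(1)$. The continuity of $u_i$,
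and of translations in $L^2$, now yields \eqref{eq:asympvel}.

So the distribution of $x/t$ in the state $U(t)\psi$ converges weakly to the
spectral measure of $\mathbf{G}$ in the state $\psi$. By proposition
\ref{prop:velocity} this has no atom at $0$, which gives \eqref{eq:ballistic}.
\end{proof}

\section{Fibre result}
\label{sec:fibre}

In this section $d$ and $\Gamma$ are arbitrary. For $B\subseteq\DL$ let
$K_B(\theta)$ be the compression of $K(\theta)$ to $\ell^2(\Z\times B)$. Set
$\beta=1+\sum_{\xi}\abs{\hV(\xi)}$. We begin by showing that the sites where
$p(\theta)$ is close to a given number fall into small, well separated clusters.

\begin{lemma}
\label{lem:chain}
There is $A>0$, depending only on $\Gamma$, with the following property. Let
$\rho\ge2$ and $\theta\in\R^d$. If $k_0,\dots,k_J\in\DL$ are distinct and
\[
\abs{k_{i+1}-k_i}+\bigl|\abs{k_{i+1}+\theta}^2-\abs{k_i+\theta}^2\bigr|\le\rho
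\]
for all $i$, then $J\le\rho^A$.
\end{lemma}

\begin{proof}
By the span of a segment of the sequence we mean the span of the differences of
its terms. Suppose a segment with $J''$ steps has span $X$, and that all of its
subsegments with $J'\le J''$ steps also have span $X$. For $\abs{i-j}\le J'$ we have
\[
\abs{k_j-k_i}\le J'\rho\quad\text{and}\quad
\abs{(k_i+\theta)\cdot(k_j-k_i)}\le(J'\rho)^2 .
\]
For each $k_i$ in the segment, some of these differences form a basis of $X$. The
Gram determinant of independent vectors in $\DL$ is bounded below. Hence, by
Cramer's rule, the orthogonal projection of $k_i+\theta$ onto $X$ is bounded by a
fixed power of $J'\rho$. This projection preserves distances between terms of the
segment, so $J''\le(J'\rho)^{A_1}$ with $A_1\ge1$ depending only on $\Gamma$.

Put $J_0=1$ and $J_{r+1}=\lfloor(J_r\rho)^{A_1}\rfloor+1$. By induction, the span of
any segment with $J_r$ steps has dimension at least $r+1$. Therefore $J<J_d$.
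\end{proof}

\begin{lemma}
\label{lem:cells}
For each $N$ there is $C_N$, depending only on $N$, $V$, $T$ and $\Gamma$, such
that the following holds. Given $B\subseteq\DL$, $\theta\in\C^d$, $z\in\C$ and
$D\ge1$, we can partition $\Z\times B$ into \emph{cells} of diameter at most $D$ so that
\begin{equation}
\label{eq:cells}
\Bigl(\sum_j\norm{(K_B(\theta)-z)1_{\Omega_j}\phi}^2\Bigr)^{1/2}
\le C_N\bigl(\norm{(K_B(\theta)-z)\phi}+D^{-N}\norm{\phi}\bigr)
\end{equation}
for all $\phi\in\Dom K_B(\theta)$ and all disjoint unions of cells $\Omega_j$.
\end{lemma}

\begin{proof}
Let $\cS$ be the set of sites in $\Z\times B$ where
$\abs{\Real(p(\theta)-z)}\le2\beta$. For $\rho\ge2$ join two points of $\cS$ if
their distance is at most $2\rho$. As cells take the $\rho$-neighbourhoods of the
connected components, together with all remaining single sites. By lemma
\ref{lem:chain}, applied with $\Real\theta$, their diameters are at most
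$\rho^{A'}$ for a fixed $A'$. Choose $\rho=D^{1/A'}$. (If $D<2^{A'}$ take single
sites as cells; \eqref{eq:cells} is then immediate.)

Set $f=(K_B(\theta)-z)\phi$. Using this equation off $\cS$ we get
\[
\abs{\phi}\le1_{\cS}\abs{\phi}+\abs{f}+(2\beta)^{-1}\abs{\hV}*\abs{\phi},
\]
and iteration gives
\begin{equation}
\label{eq:pointwise}
\abs{\phi}\le h*\bigl(1_{\cS}\abs{\phi}+\abs{f}\bigr),\qquad
h=\sum_{i\ge0}\bigl(\abs{\hV}/2\beta\bigr)^{*i}.
\end{equation}
The sequence $h$ is rapidly decreasing, since it consists of the Fourier
coefficients of the reciprocal of a smooth non-vanishing function. Now
\[
\sum_j\bigl|[V,1_{\Omega_j}]\phi\bigr|(\xi)
\le2\sum_{\xi'}\abs{\hV(\xi-\xi')}\,\abs{\phi(\xi')},
\]
where $\xi'$ runs over the sites outside the cell of $\xi$. Insert
\eqref{eq:pointwise}. Such $\xi$ and $\xi'$ cannot both lie within distance $\rho$
of a point $\xi''\in\cS$, so $\abs{\xi-\xi'}+\abs{\xi'-\xi''}>\rho$ in every term
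which involves $\phi(\xi'')$. By Young's inequality the $\ell^2$ norm of the right
hand side is at most $C\norm{f}+C_N'\rho^{-NA'}\norm{\phi}$. Since
$(K_B(\theta)-z)1_{\Omega_j}\phi=1_{\Omega_j}f+[V,1_{\Omega_j}]\phi$ we obtain
\eqref{eq:cells}.
\end{proof}

We record a consequence for real $\theta$ and $E$. Let $k\in B$, and suppose
$B'\subseteq B$ contains all points of $B$ within distance $D$ of $k$. Applying
\eqref{eq:cells} to the union of the cells which meet $\Z\times\{k\}$ gives
\begin{equation}
\label{eq:local}
\dist\bigl(E,\spec K_{B'}(\theta)\bigr)\,\norm{\phi(\cdot,k)}
\le C_N\bigl(\norm{(K_B(\theta)-E)\phi}+D^{-N}\norm{\phi}\bigr).
\end{equation}

Separated sets of momenta have different velocities, so their spectra are rarely close.

\begin{lemma}
\label{lem:double}
Let $B,B'\subset\DL$ be finite. Suppose there are a unit vector $\be$ and $R\ge1$
with $R\le\be\cdot(k-k')\le24R$ for all $k\in B$ and $k'\in B'$. For
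$0<\epsilon\le1$, the set of $\theta$ in a fixed ball for which
\[
\dist\bigl(\spec K_B(\theta),\spec K_{B'}(\theta)\bigr)<\epsilon
\]
has measure at most $C\epsilon\,\#B\,\#B'$, where $C$ depends only on $T$ and the ball.
\end{lemma}

\begin{proof}
The operator $K_B(\theta+r\be)$ has compact resolvent and depends analytically on
$r\in\R$. Its monodromy is a unitary matrix of size $\#B$. By Rellich's theorem its
spectrum is therefore given, modulo $\omega\Z$, by $\#B$ analytic functions of $r$.
Their derivatives have the form $2\ipd{\be\cdot(k+\theta+r\be)u}{u}$ with $u$ a unit
vector supported in $\Z\times B$. The same holds for $B'$. The difference of two
such functions, one for each set, thus has derivative in $[2R,48R]$. On a bounded
interval it comes within $\epsilon$ of $O(R)$ points of $\omega\Z$, and it stays
within $\epsilon$ of each on a set of length at most $\epsilon/R$. Now sum over
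pairs and use Fubini's theorem.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:fibre} and proposition \ref{prop:compact}]
Let $B(k)$ and $B'(k)$ be the sets of points of $\DL$ within distance $\abs{k}/4$
of $k$ and of $0$ respectively. By lemma \ref{lem:double} and the Borel-Cantelli
lemma, almost every $\theta$ satisfies
\begin{equation}
\label{eq:nonres}
\dist\bigl(\spec K_{B(k)}(\theta),\spec K_{B'(k)}(\theta)\bigr)\ge\abs{k}^{-3d-1}
\end{equation}
for all but finitely many $k$. Fix such a $\theta$. Call $E\in\R$ \emph{accessible}
if there is an $L$-quasimode at $E$ for every sufficiently large $L$.

Let $E$ be accessible. For large $k$ it lies within $(\abs{k}/4)^{-\nu}$ of
$\spec K_{B'(k)}(\theta)$. By \eqref{eq:nonres} its distance from
$\spec K_{B(k)}(\theta)$ is then at least $\abs{k}^{-3d-1}/2$. Hence
\eqref{eq:local} gives, for all $N$ and with new constants $C_N$,
\begin{equation}
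\label{eq:tight}
\norm{\phi(\cdot,k)}\le C_N\bigl(\abs{k}^{3d+1}\norm{(K(\theta)-E)\phi}
+\abs{k}^{-N}\norm{\phi}\bigr)
\end{equation}
for all $\phi\in\Dom K(\theta)$ and all $k$ outside a finite set. In particular,
an $L$-quasimode $\psi$ satisfies
\[
\sum_{\abs{k}\ge R}\norm{\psi(\cdot,k)}^2\le C\bigl(L^{7d+2-2\nu}+R^{-1}\bigr)
\le C\bigl(L^{-1}+R^{-1}\bigr)
\]
for large $R$. On bounded sets of $k$ the equation controls $\norm{n\psi}$. So any
sequence of $L_j$-quasimodes with $L_j\to\infty$ has a norm convergent subsequence,
and the limit is an eigenvector. Thus $E$ is an eigenvalue and has the property
stated in proposition \ref{prop:compact}. Furthermore \eqref{eq:tight} shows that
the normalised eigenvectors decay rapidly and uniformly in $k$, and hence, by the
equation, in $n$. They are therefore smooth and span a finite dimensional space.

Now let $\mu$ be the spectral measure of $K(\theta)$ for the basis vector at a site
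$\xi_0$. For $\mu$-almost every $E$ there is $c>0$ such that
$\mu([E-\epsilon,E+\epsilon])\ge c\epsilon$ for all small $\epsilon$. Apply the
spectral projection of this interval to the basis vector, and normalise. The
resulting $\phi$ satisfies
\[
\norm{(K(\theta)-E)\phi}\le\epsilon\quad\text{and}\quad
\abs{\phi(\xi_0)}\ge(c\epsilon)^{1/2}.
\]
Take $N=2\nu+2$, $\epsilon=L^{-N}$ and $D=L/2$ in lemma \ref{lem:cells}, and let
$\Omega$ be the cell of $\xi_0$. Then
$\norm{(K(\theta)-E)1_\Omega\phi}\le CL^{-\nu-1}\norm{1_\Omega\phi}$, so a multiple
of $1_\Omega\phi$ is an $L$-quasimode when $L$ is large. Hence $\mu$-almost every
$E$ is accessible. It follows that $\mu$ is carried by eigenvalues, and that its
atoms are accessible. As $\xi_0$ is arbitrary, the spectrum is pure point and every
eigenvalue is accessible.
\end{proof}

\section{Carleman estimates}
\label{sec:carl}

Throughout this section $Y$ is the set given in proposition \ref{prop:carl}, and
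constants may depend on a ball containing it. We first choose $\be$, $\delta$ and
$Y'$ so that
\begin{equation}
\label{eq:gap}
\abs{v}=\abs{\be\cdot(k+\theta)}\ge8\delta
\quad\text{for all $k\in\DL$ and $\theta\in Y'$.}
\end{equation}
In case (i) take $\be=1$, and in case (iii) take $\be$ orthogonal to $m_0$. Then
$\be\cdot\DL$ is discrete, so \eqref{eq:gap} holds on a subset $Y'$ of positive
measure once $\delta\in(0,1)$ is small enough.

In case (ii) take a primitive vector $m\in\DL$ of large length $M$, and set
$\be=m/M$ and $\delta=M^{-2}/8$. Constants denoted by $c$ or $C$ will not depend on
$M$. By a \emph{line} we mean a coset $\ell$ of $\Z m$ in $\DL$. The values of
$\be\cdot k$ on a line form a progression with step $M$. By rationality
$\be\cdot\DL\subseteq(\sigma/M)\Z$, so at most $CM^2$ different progressions occur.

For a line $\ell$ and a power of two $L\ge M/4$ put
\begin{align*}
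B_\pm&=\{k\in\ell:L/2\le\pm\be\cdot k\le3L\},\\
B'_\pm&=\{k\in\ell:-3L\le\pm\be\cdot k\le L/4\}.
\end{align*}
Let $Y'$ be the set of $\theta\in Y$ for which the inequality in \eqref{eq:gap}
holds and
\begin{equation}
\label{eq:linesep}
\dist\bigl(\spec K_{B_\pm}(\theta),\spec K_{B'_\pm}(\theta)\bigr)\ge L^{-3}
\end{equation}
for all $\ell$ and $L$ and for both signs. The first condition removes a set of
measure at most $C/M$. The component of $k+\theta$ orthogonal to $\be$ is constant
on $\ell$, so it shifts the two spectra in \eqref{eq:linesep} equally. Hence
\eqref{eq:linesep} depends on $\ell$ only through its progression. By lemma
\ref{lem:double} it removes a set of measure at most
\[
C\sum_LM^2(L/M)^2L^{-3}\le C/M .
\]
Thus $Y'$ has positive measure when $M$ is large. The purpose of
\eqref{eq:linesep} is to transfer the gap \eqref{eq:gap} to approximate
eigenvectors of $K_\ell(\theta)$.

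\begin{lemma}
\label{lem:line}
In case {\upshape(ii)} let $M$ be large, $\theta\in Y'$, $D\ge M$ and $E\in\R$. Let
$\ell$ be a line and let $\psi\in\ell^2(\Z\times\ell)$ be a unit vector supported in
$\{\abs{v}\le D\}$. If $\norm{(K_\ell(\theta)-E)\psi}\le D^{-5}$ then
$\abs{\ipd{v\psi}{\psi}}\ge4\delta$.
\end{lemma}

\begin{proof}
Suppose $\psi(\cdot,k)$ and $\psi(\cdot,k')$ are non-zero and $v$ has opposite
signs at $k$ and $k'$. Set $a=\max\{\abs{\be\cdot k},\abs{\be\cdot k'}\}$, so
$M/2\le a\le2D$. We claim that
\begin{equation}
\label{eq:onesign}
\min\bigl\{\norm{\psi(\cdot,k)},\norm{\psi(\cdot,k')}\bigr\}\le Ca^{-2}.
\end{equation}
By symmetry assume $a=\be\cdot k$, and choose a power of two $L$ with $L\le a<2L$.
Then $-2L\le\be\cdot k'\le\abs{\theta}$. So $B_+$ contains the points of $\ell$
within $L/8$ of $k$, and $B_+'$ contains those within $L/8$ of $k'$. By
\eqref{eq:linesep} one of the two corresponding spectra is at distance at least
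$L^{-3}/2$ from $E$. Hence \eqref{eq:local} bounds the left hand side of
\eqref{eq:onesign} by $CL^3(D^{-5}+L^{-5})$, which proves the claim.

Since $\norm{\psi}=1$ there is $k'\in\ell$ with
\[
\norm{\psi(\cdot,k')}\ge cM/\max\{M,\abs{\be\cdot k'}\}.
\]
For large $M$ this exceeds the right hand side of \eqref{eq:onesign}, whatever the
choice of $k$. Thus $\norm{\psi(\cdot,k)}\le C\max\{M,\abs{\be\cdot k}\}^{-2}$ at
all points where the sign of $v$ differs from its sign at $k'$. The sum of
$(1+\abs{v})\norm{\psi(\cdot,k)}^2$ over these points is at most $CM^{-3}$. Using
\eqref{eq:gap} at the other points we get
$\abs{\ipd{v\psi}{\psi}}\ge M^{-2}-CM^{-3}\ge4\delta$.
\end{proof}

Set $\gamma=1/(8\nu+16)$. In case (ii) put $\lambda_0=M^{-1/\gamma}$, and in the
other cases let $\lambda_0$ be any sufficiently small number. In every case we can
make $\lambda_0$ as small as we wish, with $\lambda_0\le\delta/2$.

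If $s=0$ and $\abs{\Imag z}\le\delta\lambda$ then \eqref{eq:gap} gives
\begin{equation}
\label{eq:thomas}
\abs{\Imag(p(\theta+\zeta\be)-z)}=\abs{2\lambda v-\Imag z}\ge15\delta\lambda .
\end{equation}
So for $\delta\lambda\ge\beta$ the operator $K_\zeta-z$ is invertible, and its
inverse has norm at most $(14\delta\lambda)^{-1}$. For smaller weights we have a
similar bound on distant cells.

\begin{lemma}
\label{lem:far}
Let $\theta\in Y'$, $\lambda>0$ and $\abs{\Imag z}\le\delta\lambda$. Suppose that either
\begin{itemize}
\item[\upshape (a)] $\abs{s}\le\lambda\le\lambda_0$ and $D=\lambda^{-\gamma}$, or
\item[\upshape (b)] $s=0$, $\lambda\ge\lambda_0$ and $D$ is sufficiently large.
\end{itemize}
If the support of $\phi$ has diameter at most $D$ and lies in
$\{\abs{k}\ge D^8\}$, then
\[
\norm{(K_\zeta-z)\phi}\ge\delta\lambda\norm{\phi}.
\]
\end{lemma}

\begin{proof}
We may assume $\delta\lambda\le\beta$. In both alternatives $D$ is large, and in
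case (ii) we have $D\ge M$. Suppose the inequality fails for a unit vector $\phi$.
Since
\[
\Imag\ipd{(K_\zeta-z)\phi}{\phi}=2\lambda\ipd{(v+s)\phi}{\phi}-\Imag z
\]
we get $\abs{\ipd{v\phi}{\phi}}\le2\delta$. By \eqref{eq:gap}, $v$ must take both
signs on the support of $\phi$, so $\abs{v}\le D$ there. This is impossible when $d=1$.

Let $d=2$, and let $w$ be the component of $k+\theta$ orthogonal to $\be$. On the
support of $\phi$ it has constant sign and $\abs{w}\ge D^8/2$. Write
$p=p(\theta+\zeta\be)$, so
\[
\Real p=\omega n+(v+s)^2+w^2-\lambda^2 .
\]
As $\norm{(p-z)\phi}\le2\beta$, the support contains a site $(n_0,k_0)$ at which
$\abs{p-z}\le2\beta$. Let $\ell$ be the set of $k\in\DL$ at which $w$ takes the same
value as at $k_0$. This is a line in case (ii) and a single point in case (iii).
At any site of the support with $k\notin\ell$, the value of $w$ differs from its
value at $k_0$ by at least $cD^{-2}$. In case (iii) this is the Diophantine
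condition, while in case (ii) the values of $w$ are spaced by at least $c/M$. At
such sites $\abs{p-z}\ge cD^6-CD^2$. Hence $\psi=1_{\Z\times\ell}\phi$ satisfies
$\norm{\phi-\psi}\le CD^{-6}$, and so
\begin{gather}
\label{eq:slow}
\abs{\ipd{v\psi}{\psi}}\le2\delta+CD^{-11}\le3\delta\norm{\psi}^2,\\
\label{eq:online}
\norm{(K_\ell(\theta+\zeta\be)-z)\psi}\le\delta\lambda+CD^{-6}.
\end{gather}
In case (iii) $v$ is constant on the support of $\psi$, so \eqref{eq:slow}
contradicts \eqref{eq:gap}.

It remains to treat case (ii). Under (a) we have $\lambda\le D^{-8}$, so
\eqref{eq:online} gives
\[
\norm{(K_\ell(\theta)-\Real z)\psi}\le C\lambda D+CD^{-6}\le D^{-5}\norm{\psi}.
\]
Lemma \ref{lem:line} now contradicts \eqref{eq:slow}. Under (b), note that the
compression of $V$ to $\Z\times\ell$ involves only the coefficients $\hV(n,jm)$
with $j\ne0$. Its norm is $O(M^{-N})$ for every $N$, and so is at most
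$\delta\lambda_0$ when $M$ is large. By \eqref{eq:thomas} the left hand side of
\eqref{eq:online} is then at least $14\delta\lambda\norm{\psi}$. This is a
contradiction for large $D$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:carl}]
Let $\zeta$ and $D$ be as in lemma \ref{lem:far}, and take the cells given by lemma
\ref{lem:cells} for $K_\zeta-z$. Let $\phi_0$ be the restriction of $\phi$ to the
union of the cells which meet $\{\abs{k}<D^8\}$, and set $\phi_1=\phi-\phi_0$. Then
$\phi_0$ is supported in $\{\abs{k}\le2D^8\}$. Lemma \ref{lem:far} applies on each
remaining cell, so \eqref{eq:cells} gives
\begin{equation}
\label{eq:final}
\norm{(K_\zeta-z)\phi_0}+\delta\lambda\norm{\phi_1}
\le2C_N\bigl(\norm{(K_\zeta-z)\phi}+D^{-N}\norm{\phi}\bigr).
\end{equation}
If $\abs{s}\le\lambda\le\lambda_0$ then $D^8=\lambda^{-1/(\nu+2)}$. Choosing
$N=3/\gamma$, and $\lambda_0$ small enough that $2C_N\lambda_0\le1$, we obtain part (a).

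In this range $2C_ND^{-N}\le\lambda^2\le\delta\lambda/2$. When $s=0$ and
$\lambda\ge\lambda_0$ we can arrange $2C_ND^{-N}\le\delta\lambda/2$ by increasing
$D$. In either situation \eqref{eq:final} implies
\[
\norm{\phi}\le C_\zeta\bigl(\norm{(K_\zeta-z)\phi}
+\norm{1_{\{\abs{k}\le2D^8\}}\phi}\bigr).
\]
The projection in the last term is compact as a map from $\Dom K_\zeta$ to
$\ell^2(\cZ)$. Hence $K_\zeta-z$ has closed range and finite dimensional kernel.
The pairs $(\zeta,z)$ in part (b) form a connected set, so the index is constant on
it (\cite[\S IV.5]{Ka}). By \eqref{eq:thomas} the operator is invertible when $s=0$
and $\lambda$ is large. The index is therefore $0$, which completes part (b).
\end{proof}

\end{document}
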